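# The local-global principle and prime points for thin subgroups of SO(n,1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Q$ be an integral quadratic form of signature $(n,1)$, and let $\Gamma<\mathrm{SO}_Q(\mathbb Z)$ be Zariski dense with critical exponent $\delta$. Uniform spectral gaps and the affine sieve produce almost prime values of polynomials on the orbits of $\Gamma$. We show that when $\delta$ is large, polynomial equations can be solved exactly on these orbits. If $\delta>(n+5)/2$, a linear form represents every sufficiently large admissible integer. If $n$ is large and $\delta/n$ is close to $1$, the same holds for nonsingular polynomials of any given degree, and the prime conjecture of Bourgain–Gamburd–Sarnak holds for nonsingular systems. For geometrically finite groups, cusps allowed, we prove an analogue of Birch's asymptotic formula and a prime number theorem. The main new tool is a bound for integer points on subvarieties of $\mathrm{SO}(n,1)$.

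## 1. Introduction

Diophantine problems in many variables are well understood when the variables range over a lattice. Birch [Bir62] showed that a nonsingular system of forms has the expected number of integral solutions once the number of variables is large. On certain orbits of arithmetic groups one can also find points with prime coordinates [NS10].

Much less is known on an orbit $\Gamma w$ of a thin group. The basic tool is a uniform spectral gap for congruence covers. This goes back to Bourgain–Gamburd–Sarnak [BGS11], and Sarkar [Sar26] recently treated the remaining geometrically finite subgroups of $\mathrm{SO}_Q(\mathbb Z)$. The gap controls orbit points of size $T$ modulo integers up to a small power of $T$. It yields an upper bound for the number of prime points and a lower bound for the number of almost prime points [Sar26, Theorem 1.6]. The two conjectures which motivate the subject ask for more.

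- The *prime conjecture* [BGS10] predicts that distinct irreducible polynomials without local obstruction are simultaneously prime on a Zariski dense subset of the orbit.
- The *local-global conjecture* (see [Kon13]) predicts that a sufficiently large orbit represents every large integer that it represents modulo every $q$.

For one linear form in low dimension, Bourgain–Kontorovich [BK10, BK14a, BK14b] and Fuchs–Stange–Zhang [FSZ19] proved the second conjecture up to a set of density zero. That set can be infinite [HKRS24]. Results without exceptions are known for special orbits whose groups contain congruence subgroups of smaller arithmetic groups [Kon19, Nak14]. The same feature gives prime pairs in Apollonian packings [Sarn07]. See [Shk26, Zha26] for recent work on Zaremba's conjecture.

In this paper we prove both conjectures, for nonsingular polynomials of any degree, under a hypothesis on the dimension and the critical exponent alone.

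### 1.1. Main theorems for arbitrary thin groups

Put $d=n+1$. Let $Q(x)=\langle x,x\rangle=x^{\mathsf T}Jx$, where $J$ is a symmetric integer matrix of signature $(n,1)$. Let $G=\mathrm{SO}_Q(\mathbb R)^\circ$ and $G(\mathbb Z)=G\cap \mathrm{SL}_d(\mathbb Z)$. Let $\Gamma<G(\mathbb Z)$ be **any** Zariski dense subgroup, with critical exponent $\delta\le n-1$. Let $w\in\mathbb Z^d$ be primitive.

Let $F=(F_1,\dots,F_r)$ be integer polynomials of a common degree $k\geq1$, with leading forms $F^*=(F_1^*,\dots,F_r^*)$. For $k=1$, we call $F$ *nonsingular* if the $F_j^*$ are linearly independent. For $k\ge2$, we require that $\nabla F_1^*,\dots,\nabla F_r^*,\nabla Q$ be linearly independent at every nonzero complex solution of $F^*=Q=0$.

**Assumption 1.1.** The system $F$ is nonsingular, and one of the following holds.

- **(A)** $k=r=1$ and $\delta>(n+5)/2$.
- **(B)** $k\ge2$ and $n\ge 2^{k+8}kr\,(n-\delta+kr)$.
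- **(C)** $k=1$, $r\geq2$ and $n\ge C_r(n-\delta)$, where $C_r$ is a sufficiently large constant depending only on $r$.

For $r=1$, an integer is *admissible* if it lies in $F(\Gamma w)$ modulo every $q$.

**Theorem 1.2.** *Let $r=1$ and impose Assumption 1.1. If $k\ge2$, suppose also that $n\ge n_0(k)$, a constant depending only on $k$. If $\limsup F(x)/|x|^k>0$ as $x\to\infty$ in $\Gamma w$, then every sufficiently large admissible integer belongs to $F(\Gamma w)$.*

Call $x$ a *prime point* if $|F_1(x)|,\dots,|F_r(x)|$ are all prime. We say that $F$ has *no local obstruction* if, for every $q$, some $x\in\Gamma w$ has $F_1(x)\cdots F_r(x)$ coprime to $q$.

**Theorem 1.3.** *Impose Assumption 1.1. If $F$ has no local obstruction, then the prime points of $\Gamma w$ are Zariski dense in the quadric $Q(x)=Q(w)$.*

### 1.2. Asymptotics for geometrically finite groups

Let $\mathfrak m$ be the probability measure on the closure $\mathcal O$ of $\Gamma w$ in $\widehat{\mathbb Z}^d$ which is uniform modulo every integer. When $\Gamma$ is geometrically finite and $Q(w)\le0$, Oh–Shah [OS13] showed that the measures $T^{-\delta}\sum_{x\in\Gamma w}\delta_{x/T}$ converge to a nonzero measure $\mathfrak n$ on the null cone.

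**Theorem 1.4.** *Let $\Gamma$ be torsion-free and geometrically finite, let $Q(w)\le0$, and impose Assumption 1.1(B). Let $0\le W\in C_c^\infty(\mathbb R^d\smallsetminus\{0\})$. Then $F_*\mathfrak m$ has a continuous density $\mathfrak S$ on $\widehat{\mathbb Z}^r$, and $(F^*)_*(W\mathfrak n)$ has a continuous density $\mathfrak J$ on $\mathbb R^r$. Uniformly in $m\in\mathbb Z^r$,*
$$\sum_{x\in\Gamma w,\ F(x)=m}W(x/T)=\bigl(\mathfrak S(m)\,\mathfrak J(m/T^k)+o(1)\bigr)\,T^{\delta-kr}.$$
*Moreover, for any norm $\|\cdot\|_*$ on $\mathbb R^d$,*
$$\#\{\text{prime points }x\in\Gamma w:\|x\|_*\le T\}=(\mathfrak S^*+o(1))\,\frac{\#\{x\in\Gamma w:\|x\|_*\le T\}}{(k\log T)^r}.$$
*Here $\mathfrak S^*$ is the mean of $\mathfrak S$ over $(\widehat{\mathbb Z}^\times)^r$. It is positive if $F$ has no local obstruction.*

In this range, the sieve bounds of [Sar26, Theorem 1.6] are thus replaced by an asymptotic formula for primes.

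**Remark 1.5.** Thin geometrically finite groups with $\delta$ arbitrarily close to $n-1$ exist for every $n\ge3$ [KK23]. So the theorems have examples for all $k$ and $r$. They say nothing about small critical exponents or about $n\le7$, and the error terms are not effective.

### 1.3. Proof outline and organization

- Section 2 collects geometric and local facts. Section 3 reduces the theorems to a bound for exponential sums over the orbit.
- To bound such a sum, we write orbit points as $gy$ with $g\in\Gamma$ short. We then apply Cauchy–Schwarz and let $y$ range over a full box, as in [BK10, BK14a]. This leaves Weyl sums for $F\circ g-F\circ g'$, which are small unless that system is very singular.
- Section 4 is the core of the paper. It shows that the singular pairs $(g,g')$ are rare, with a saving whose exponent is proportional to $n$. Section 5 deduces the exponential sum bound.
- Section 6 treats geometrically finite groups. Section 7 treats arbitrary groups, using free semigroups of the kind built by Bishop–Jones [BJ97].
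- Several linear forms need an additional Diophantine argument, given in Section 8.

Our bounds lose no factor $T^\epsilon$. The major arcs therefore involve only bounded moduli, and no spectral gap is needed.

## 2. Preliminaries

Implied constants may depend on $Q,\Gamma,w,F$ and on fixed auxiliary choices. We write $e(t)=e^{2\pi it}$, and $\|\theta\|_{\mathbb Z}$ for the sup-distance from $\theta$ to the nearest integer vector. The kernel of reduction of $\Gamma$ modulo $M$ is $\Gamma(M)$.

### 2.1. Hyperbolic geometry

Realize $\mathbb H^n$ as the future sheet of $Q=-1$. Fix $o\in\mathbb H^n$ proportional to an integer vector. We use the Euclidean norm $|x|^2=Q(x)+2\langle x,o\rangle^2$, and write $\hat x=x/|x|$. The operator norm on $G$ is $\|g\|=e^{d(o,go)}$. We identify $\partial\mathbb H^n$ with the future null unit vectors, and denote the limit set by $\Lambda$.

Let $\xi_g\in\partial\mathbb H^n$ be the direction of $go$ seen from $o$. The Cartan decomposition gives
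$$gx=-\|g\|\,\langle x,\xi_{g^{-1}}\rangle\,\xi_g+O(|x|),\qquad\text{so}\qquad \widehat{gx}=\pm\xi_g+O(|x|/|gx|).\tag{2.1}$$
Applying this to two distinct limit points shows that $\operatorname{dist}(\xi_g,\Lambda)\ll\|g\|^{-1}$ for $g\in\Gamma$. Hence
$$\operatorname{dist}(\hat x,\pm\Lambda)\ll|x|^{-1}\qquad(x\in\Gamma w).\tag{2.2}$$
By discreteness, uniformly in $R\ge1$ and $\xi$,
$$\#\{g\in G(\mathbb Z):\|g\|\asymp R,\ |\xi_g-\xi|\ll 1/R\}\ll1.\tag{2.3}$$

Put $\Pi_{\xi,\eta}x=-\langle x,\eta\rangle\xi$.

**Lemma 2.1.** *Let $\xi,\eta\in\Lambda$, $M\ge3$ and $\epsilon>0$. For all large $\lambda$, every coset of $\Gamma(M)$ in $\Gamma$ contains an element $h$ with $\|h/\lambda-\Pi_{\xi,\eta}\|<\epsilon$.*

*Proof.* For $\gamma\in\Gamma$, the map $\gamma\Pi_{\xi,\eta}$ is a positive multiple of some $\Pi_{\xi',\eta}$. So it suffices to treat the trivial coset. The group $\Gamma(M)$ is Zariski dense with limit set $\Lambda$. Its length spectrum is therefore non-arithmetic [Ben00], and its geodesic flow $a_t$ is topologically mixing on the non-wandering set [Dal00].

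Take frames $g_1,g_2$ with endpoints in $\Lambda$, the first pointing to $\xi$ and the second coming from $\eta$. For every large $t$, mixing gives an element $h=g_1'a_tm(g_2')^{-1}$ of $\Gamma(M)$. Here $g_i'$ is close to $g_i$, and $m$ is a rotation commuting with $a_t$. Then $e^{-t}h$ is close to a fixed positive multiple of $\Pi_{\xi,\eta}$. ∎

### 2.2. Local densities

The points of $\mathbb C^d$ where $\nabla F_1^*,\dots,\nabla F_r^*,\nabla Q$ are dependent form a cone $\mathcal S$. Nonsingularity implies
$$\dim\mathcal S\le r+1.\tag{2.4}$$
The critical locus of $(F,Q)$ obeys the same bound, because its cone at infinity lies in $\mathcal S$.

For a reduced fraction $a/q\in\mathbb Q^r$, put $\mathcal G(a/q)=\int e(a\cdot F/q)\,d\mathfrak m$.

**Lemma 2.2.** *Suppose $\mathcal G(a/q)\ll q^{-A}$ for some $A>r+1$. Then*
$$\mathfrak S(m)=\sum_{a/q\in(\mathbb Q/\mathbb Z)^r}\mathcal G(a/q)\,e(-a\cdot m/q)$$
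*is a continuous density for $F_*\mathfrak m$, and the following hold.*

1. *If $F$ has no local obstruction, then $\mathfrak S\gg1$ on some residue class with invertible coordinates.*
2. *If $r=1$ and $n\ge n_0(k)$, then $\mathfrak S\gg1$ on $F(\mathcal O)$. One may take $n_0(1)=6$.*

*Proof.* The first assertion is Fourier inversion.

Let $V_p$ be the set of primitive $x\in\mathbb Z_p^d$ with $Q(x)=Q(w)$. By strong approximation [Wei84], the closure of $\Gamma$ contains the image of an open subgroup of $\mathrm{Spin}_Q(\widehat{\mathbb Z})$. Such a subgroup has open orbits on each $V_p$, and it is transitive for almost all $p$. So for a finite set $S$ of primes,
$$\mathcal O=\mathcal O_S\times\prod_{p\notin S}V_p,$$
with $\mathcal O_S$ open in $\prod_{p\in S}V_p$. By uniqueness of the invariant measure, $\mathfrak m$ is the product of the normalized volume measures.

Thus $\mathfrak S=\sigma_S\prod_{p\notin S}\sigma_p$, with continuous factors and $\sigma_p=1+O(p^{r-A})$. Enlarge $S$ so that the last product is at least $1/2$ everywhere. By the implicit function theorem, $\sigma_S(F(x))>0$ whenever $x\in\mathcal O_S$ is noncritical at every $p\in S$. Such points are dense, which gives (1).

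For (2), by compactness it suffices to show that every $x\in V_p$ is a limit of noncritical points in its own fiber of $F$. By Brauer's theorem, forms of given degrees in sufficiently many variables over $\mathbb Q_p$ vanish on a common three-dimensional subspace. The required number of variables is independent of $p$ (see [Woo98]). Apply this to the Taylor components of $F$ and $Q$ at $x$. The fiber then contains an affine three-space through $x$, whereas the critical locus has dimension at most two.

For $k=1$, write $F^*=\langle v,\cdot\rangle$. A critical point $x$ is proportional to $v$. The space $v^\perp$ contains a nondegenerate subspace of dimension $n-1\ge5$ which does not contain $v$. That subspace has an isotropic vector $u$, and the points $x+tu$ do the job. ∎

## 3. The circle method for measures on an orbit

For $\theta\in(\mathbb R/\mathbb Z)^r$, define
$$\operatorname{ht}(\theta)=\min_{q\ge1}\max\bigl(q,\,T^k\|q\theta\|_{\mathbb Z}\bigr),\qquad P(\theta)=\min(\operatorname{ht}(\theta),T).$$
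Then
$$\operatorname{meas}\{\theta:\operatorname{ht}(\theta)\le P\}\ll P^{r+1}T^{-kr}.\tag{3.1}$$
The *exponential sum* of a measure on $\mathbb Z^d$ is the integral $S(\theta)$ of $e(\theta\cdot F(x))$.

**Proposition 3.1.** *Let $T\to\infty$ along a sequence, and let $\nu_T$ be positive measures on $\{x\in\mathbb Z^d:|x|\ll T\}$. Suppose that:*

1. *the image of $\nu_T$ under $x\mapsto(x/T,x)$ converges weakly on $\mathbb R^d\times\widehat{\mathbb Z}^d$ to $\nu\otimes\mathfrak m$, with $\nu\ne0$;*
2. *$S(\theta)\ll P(\theta)^{-A}$ for some $A>\max(kr,r+1)$.*

*Then Lemma 2.2 applies, and $(F^*)_*\nu$ has a continuous density $\mathfrak J$. Uniformly in $m$,*
$$\nu_T\{F=m\}=\bigl(\mathfrak S(m)\mathfrak J(m/T^k)+o(1)\bigr)T^{-kr}.\tag{3.2}$$
*Moreover,*
$$\nu_T\{\text{prime points}\}=\bigl(\mathfrak S^*\nu(\mathbb R^d)+o(1)\bigr)(k\log T)^{-r}.\tag{3.3}$$

*Proof.* Put $I(t)=\int e(t\cdot F^*)\,d\nu$. By (1), $S(a/q+t/T^k)\to\mathcal G(a/q)I(t)$ locally uniformly in $t$. For large $T$, the height of this frequency is $q\max(1,|t|_\infty)$. So (2) gives $\mathcal G(a/q)\ll q^{-A}$ and $I(t)\ll(1+|t|)^{-A}$. Both densities therefore exist and are continuous.

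We have $\nu_T\{F=m\}=\int S(\theta)e(-\theta\cdot m)\,d\theta$. By (2) and (3.1), the frequencies of height greater than $P_0$ contribute $O(P_0^{r+1-A}T^{-kr}+T^{-A})$. The remaining frequencies form finitely many disjoint arcs, on which we use the convergence above. Letting $T\to\infty$ and then $P_0\to\infty$ proves (3.2).

Now sum (3.2) over the $O(T^{kr}(\log T)^{-r})$ vectors $m\ll T^k$ with all $|m_j|$ prime. The prime number theorem in fixed progressions gives (3.3). ∎

We verify (2) for measures with the following product structure.

**Definition 3.2.** Let $1\le X\le T^{1/2}$, $Y=T/X$ and $0<s\le d$. A *block* of scale $X$ and exponent $s$ is a measure
$$\sum_g\sum_y\alpha(g)\beta(y)W_g(y/Y)\,\delta_{gy}$$
with the following properties.

- **(B1)** $\alpha$ is a positive measure of mass $O(1)$ on $\{g\in G(\mathbb Z):\|g\|\ll X\}$, and $\alpha(g)\ll X^{-s}$.
- **(B2)** $\beta$ is a positive measure on $\{y\in\mathbb Z^d:|y|\ll Y\}$. Whenever $q,K\ge1$ and $qK\le Y$, it gives mass $O((qK)^{-s})$ to the intersection of any class modulo $q$ with any ball of radius $Y/K$.
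- **(B3)** The $W_g$ lie in a fixed bounded subset of $C_c^\infty(\mathbb R^d)$.

The main technical result is proved in Section 5.

**Theorem 3.3.** *Under Assumption 1.1(B), there is $s_*$ with $0.99d\le s_*<2\delta-n+1$ such that the following holds. Put $P=P(\theta)$ and $Z=P^{1/(2kr)}$. Every block of scale $X\in[Z^{1/2},Z]$ and exponent $s>s_*$ satisfies*
$$S(\theta)\ll P^{-kr-(s-s_*)/2}.$$

## 4. Integer points on subvarieties and approximate symmetries

An element of $G$ has only one large singular value. So all its minors, of every size, are $O(\|g\|)$. We play this against divisibility of minors, in the spirit of the $p$-adic determinant method [HB02].

**Proposition 4.1.** *Let $\mathcal V$ be a variety of $d\times d$ matrices, defined over $\mathbb Q$, of dimension at most $D$. Uniformly in $g_0\in G(\mathbb Z)$ and $X\ge1$,*
$$\#\{g\in G(\mathbb Z)\cap\mathcal Vg_0:\|g\|\le X\}\ll X^{d/2+2\sqrt D}.$$

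*Proof.* **Step 1.** We claim that
$$\#\{h\in G(\mathbb Z):\|h\|\le H,\ \operatorname{rank}(h-1)\le j\}\ll H^{d/2+j}.\tag{4.1}$$
Let $L$ be the image of $h-1$, of dimension $i$ with $1\le i\le j$. Since $h$ is orthogonal, $\ker(h-1)=L^\perp$. So the row space of $h-1$ is $JL$.

The integer matrix $\bigwedge^i(h-1)$ is therefore a nonzero integer multiple of $\omega\otimes\omega'$, where $\omega,\omega'$ are primitive Plücker vectors of $L$ and $JL$. Its entries are $O(H)$ by (2.1), and $|\omega'|\asymp|\omega|$. Hence $|\omega|\ll H^{1/2}$.

The number of subspaces of $\mathbb Q^d$ of height at most $\Delta$ is $O(\Delta^d)$ [Sch68]. So there are $O(H^{d/2})$ choices for $L$. A fixed multiple of $ho-o$ is an integer vector of $L$ of size $O(H)$, which leaves $O(H^i)$ choices. Finally, $ho$ determines $h$ up to a finite stabilizer. This proves (4.1).

**Step 2.** We claim that
$$\#\{(g,g')\in G(\mathbb Z)^2:\|g\|,\|g'\|\le X,\ \operatorname{rank}(g-g')\le j\}\ll X^{d+2j}.\tag{4.2}$$
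Fix $h=g'g^{-1}$, of norm $H\le X^2$. The point $go$ lies within $\log X$ of both $o$ and $h^{-1}o$. It therefore lies within $\log(X/\sqrt H)+O(1)$ of their midpoint. By volume, there are $O((X/\sqrt H)^{n-1})$ choices for $g$. Multiplying by (4.1) and summing over dyadic $H\le X^2$ gives (4.2).

**Step 3.** Let $j=\lfloor\sqrt D\rfloor$. By (2.1), $g-g'$ is the sum of a bounded matrix and a matrix of rank at most two with entries $O(X)$. So all its minors have absolute value at most $CX^2$. Choose a prime $p$ with $CX^2<p^{j+1}\ll X^2$.

If $g\equiv g'\pmod p$, then all minors of $g-g'$ of size $j+1$ are divisible by $p^{j+1}$, and hence vanish. Thus $\operatorname{rank}(g-g')\le j$.

The $N$ elements to be counted occupy $O(p^D)$ classes modulo $p$, uniformly in $g_0$. Cauchy–Schwarz and (4.2) give
$$N^2\ll p^DX^{d+2j}\ll X^{2D/(j+1)+d+2j}\le X^{d+4\sqrt D}.\qquad∎$$

For a form $f$, let $\operatorname{Sing}f=\{x\in\mathbb C^d:\nabla f(x)=0\}$. For an integer $0\le B<d$, let $\mathcal V_B$ be the Zariski closure of the set of $g\in\mathrm O_Q(\mathbb C)$ such that
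$$\dim\operatorname{Sing}\bigl(c\cdot(F^*\circ g-F^*)\bigr)\ge d-B\quad\text{for some }c\in\mathbb C^r\smallsetminus\{0\}.$$
This variety of approximate symmetries is defined over $\mathbb Q$.

**Proposition 4.2.** *If $F$ is nonsingular and $k\ge2$, then $\dim\mathcal V_B\le d(3B+r+5)$.*

*Proof.* Fix $c\neq0$ and put $f=c\cdot F^*$. Let $H_x$ be the Hessian of $f$ at $x$, and let
$$\iota(x)=\max_{\lambda\in\mathbb C}\dim\ker(H_x-\lambda J).$$
We claim that
$$\dim\{x:\iota(x)\ge B+r+3\}<d-B.\tag{4.3}$$

If $k=2$, each kernel lies in $\mathcal S$, so this set is empty by (2.4).

If $k\ge3$, consider the cone of all $(x,u,t)\in\mathbb C^{2d+1}$ with $H_xu=t^{k-2}Ju$. Its intersection with $\{u=x,\ t=0\}$ is $\operatorname{Sing}f\subset\mathcal S$. So the cone has dimension at most $(d+1)+(r+1)$. Its fiber over $x$ has dimension at least $\iota(x)$, and (4.3) follows.

Suppose now that $\operatorname{Sing}(f\circ g-f)$ has a component of dimension at least $d-B$. By (4.3), this component has a smooth point $x$ with $\iota(x)\le B+r+2$. The Hessian
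$$E=g^{\mathsf T}H_{gx}\,g-H_x$$
of $f\circ g-f$ annihilates the tangent space of the component at $x$. Hence $\operatorname{rank}E\le B$.

The data $(c,x,gx,E)$ range over a set of dimension at most $r+2d+Bd$. Given these data, $g$ conjugates the known matrix $J^{-1}H_{gx}$ to the known matrix $\mathsf A=J^{-1}(H_x+E)$. So $g$ lies in a fixed coset of the centralizer of $\mathsf A$.

Every eigenspace of $\mathsf A$ has dimension at most $2B+r+2$. Hence that many vectors generate $\mathbb C^d$ as a $\mathbb C[\mathsf A]$-module, and the centralizer has dimension at most $d(2B+r+2)$. Adding the two bounds finishes the proof. ∎

## 5. Proof of Theorem 3.3 via Weyl differencing

The first lemma replaces $\beta$ by counting measure on a box. The loss depends on the height of $\theta$ rather than on $T$. The lemma holds for every $k\ge1$.

**Lemma 5.1.** *Every block satisfies*
$$|S(\theta)|^2\ll P(\theta)^{d-s}\sum_{g,g'}\alpha(g)\alpha(g')\,\mathcal E(g,g').$$
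*Here $\mathcal E(g,g')$ is a sum of $O(1)$ terms*
$$\Bigl|Y^{-d}\sum_{y\in\mathbb Z^d}V(y/Y)\,e\bigl(\theta\cdot(F(gy)-F(g'y))\bigr)\Bigr|,$$
*with $V$ in a fixed bounded subset of $C_c^\infty(\mathbb R^d)$.*

*Proof.* Put $U(y)=\sum_g\alpha(g)W_g(y/Y)e(\theta\cdot F(gy))$. Then $|S(\theta)|^2\ll\sum_y\beta(y)|U(y)|^2$. If $\operatorname{ht}(\theta)>Y$, use $\beta(y)\ll Y^{-s}\le P(\theta)^{d-s}Y^{-d}$ and expand the square.

Otherwise let $P=\operatorname{ht}(\theta)\le Y$. Write $\theta=a/q+t/T^k$ with $q\le P$ and $|t|_\infty\le K:=P/q$. Put $N=\lfloor Y/P\rfloor$, and partition $\mathbb Z^d$ into cells $y_0+q\{0,\dots,N-1\}^d$. By (B2), each cell has mass $O(P^{-s})$.

Let $\Delta_iU(y)=N(U(y+qe_i)-U(y))$. In one variable, the maximum of $|U|$ on a cell is at most the mean of $|U|+|\Delta U|$. Iterating this and applying Cauchy–Schwarz gives
$$\max_{\text{cell}}|U|^2\ll N^{-d}\sum_{I\subset\{1,\dots,d\}}\ \sum_{y\in\text{cell}}|\Delta_IU(y)|^2,\qquad\Delta_I=\prod_{i\in I}\Delta_i.$$

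The polynomial $\phi_g(z)=t\cdot F(Ygz)/T^k$ has coefficients $O(K)$, and $a\cdot F(gy)/q$ is constant modulo $1$ on classes modulo $q$. So $\Delta_iU$ has the same shape as $U$, with weights
$$N\Bigl(W_g(z+qe_i/Y)\,e\bigl(\phi_g(z+qe_i/Y)-\phi_g(z)\bigr)-W_g(z)\Bigr).$$
These satisfy (B3), because $Kq/Y\le1/N$. By induction the same holds for $\Delta_IU$. Now sum over the cells and expand the squares. ∎

The next lemma is Birch's [Bir62, §§2–3]. We repeat the argument because we need uniformity in the coefficients and no logarithmic loss.

**Lemma 5.2.** *Let $k\ge2$, and let $f=(f_1,\dots,f_r)$ be integer polynomials of degree at most $k$. Suppose that their parts of degree $k$ have coefficients $O(H)$. Suppose also that the locus where the gradients of these parts are dependent has codimension at least $B'$. Let $1\le Z\le Y$, and let $V$ be as in Lemma 5.1. Then either*
$$Y^{-d}\sum_yV(y/Y)e(\theta\cdot f(y))\ll Z^{-B'/2^{k-1}},$$
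*or some integer $1\le q\ll(HZ^{k-1})^r$ satisfies $\|q\theta\|_{\mathbb Z}\ll(HZ^{k-1})^rH^{-1}Y^{-k}$.*

*Proof.* Changing $Y$ by a constant factor, we may assume that $V$ is supported in $(-\frac12,\frac12)^d$. For $\mathbf h=(h_1,\dots,h_{k-1})$, let $\mathsf M(\mathbf h)$ be the $d\times r$ matrix with entries $\partial_i\partial_{h_1}\cdots\partial_{h_{k-1}}f_j$.

Difference $k-1$ times and apply Poisson summation. This bounds the $2^{k-1}$-th power of the normalized sum by a constant times
$$Y^{-(k-1)d}\sum_{|\mathbf h|_\infty<Y}\bigl(1+Y\|\mathsf M(\mathbf h)\theta\|_{\mathbb Z}\bigr)^{-d-1}.$$
Cover the torus by cubes of side $1/Y$. Taking differences in $h_1$ shows that each cube receives at most a constant times
$$\#\{|\mathbf h|_\infty<Y:\|\mathsf M(\mathbf h)\theta\|_{\mathbb Z}<1/Y\}$$
points. So the last sum is bounded by a constant times this count.

Davenport's shrinking lemma [Dav05, Lemma 12.6] concerns a real symmetric matrix $\mathsf L$ and the counts $N(a,b)=\#\{|h|_\infty<a:\|\mathsf Lh\|_{\mathbb Z}<b\}$. It states that $N(a,b)\ll\eta^{-d}N(\eta a,\eta b)$ whenever $b<a$, $ab\le1$ and $\eta\le1$. Applying it to each $h_i$ in turn, with $\eta=Z/Y$, bounds our expression by a constant times
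$$Z^{-(k-1)d}\,\#\{|\mathbf h|_\infty<Z:\|\mathsf M(\mathbf h)\theta\|_{\mathbb Z}<Z^{k-1}Y^{-k}\}.$$

If some $\mathsf M(\mathbf h)$ counted here has rank $r$, Cramer's rule gives the second alternative. Otherwise all these $\mathbf h$ lie on the cone $\operatorname{rank}\mathsf M<r$. Intersecting with the diagonal $h_1=\dots=h_{k-1}$ shows that this cone has codimension at least $B'$. It is defined by equations of bounded degree, so it contains $O(Z^{(k-1)d-B'})$ of the points. ∎

*Proof of Theorem 3.3.* Assumption 1.1(B) implies $n\ge6144r$. Take $B=\lceil d/120\rceil$ and $B'=B-r+2$. Then $B'>n/128$, and Proposition 4.2 gives $\dim\mathcal V_B\le d^2/36$. Put
$$s_*=d+2kr-\frac{B'}{2^kkr}.$$
Then $0.99d\le s_*<d-2(n-\delta)=2\delta-n+1$.

We apply Lemma 5.1. By Proposition 4.1 and (B1), the pairs with $g\in\mathcal V_Bg'$ have total weight
$$\ll X^{5d/6-s}\ll Z^{-B'}.$$

For any other pair, consider $f=F\circ g-F\circ g'$. Every nontrivial combination of its parts of degree $k$ has singular locus of dimension at most $d-B-1$. The union of these loci over $\mathbb P^{r-1}$ has dimension at most $d-B'$. So Lemma 5.2 applies with $H=X^k$.

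Its second alternative would give
$$\operatorname{ht}(\theta)\ll(X^kZ^{k-1})^r\le P^{1-1/(2k)},$$
which is impossible for large $P$. Therefore
$$|S(\theta)|^2\ll P^{d-s}Z^{-B'/2^{k-1}}=P^{-2kr-(s-s_*)}.\qquad∎$$

## 6. Proof of Theorem 1.4 via Patterson–Sullivan theory

In this section $\Gamma$ is torsion-free and geometrically finite, and $Q(w)\le0$. After a change of sign, $w$ is future pointing. Put $s=2\delta-n+1\le\delta$.

For $\xi\in\Lambda$, let $\xi(\rho)$ be the point at distance $\log(1/\rho)$ from $o$ on the ray to $\xi$. We use the standard description of cusps [Bow93]. There is an invariant family of disjoint horoballs, not containing $o$, outside which these rays stay a bounded distance from $\Gamma o$. Inside a horoball of rank $\kappa\le n-1$, they stay a bounded distance from a totally geodesic $\mathbb H^{\kappa+1}$.

Let $\mu$ be the Patterson–Sullivan measure at $o$. The global measure formula [SV95] states that
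$$\mu(B(\xi,\rho))\asymp\rho^\delta e^{(\kappa-\delta)\,d(\xi(\rho),\Gamma o)}.\tag{6.1}$$
Here $\kappa$ is the rank of the horoball containing $\xi(\rho)$, and the exponential is omitted if there is none. In particular, $\mu(B(\xi,\rho))\ll\rho^s$.

### 6.1. Non-concentration

**Lemma 6.1.** *Let $\rho\le R\le1$. A $\rho$-separated subset of $\Lambda$ of diameter at most $R$ has $O(\rho^{-\delta}R^s)$ elements.*

*Proof.* If $\xi(\rho)$ lies in no horoball of rank less than $\delta$, then $\mu(B(\xi,\rho))\gg\rho^\delta$. Such points obey the stated bound by (6.1).

Now fix $\kappa<\delta$, and consider the $\xi$ for which $\xi(\rho)$ lies in a horoball of rank $\kappa$. Group them according to the dyadic scale $\rho'\geq\rho$ at which the ray enters this horoball.

Suppose $\rho'\le R$. Then $\mu(B(\xi,\rho'))\asymp\rho'^\delta$, so the group is covered by $O(R^s\rho'^{-\delta})$ balls of radius $\rho'$. Each such ball involves $O(1)$ horoballs. For one ball and one horoball, the points $\xi(\rho)$ are uniformly separated. They lie in a hyperbolic ball of radius $\log(\rho'/\rho)+O(1)$, near a copy of $\mathbb H^{\kappa+1}$. So there are $O((\rho'/\rho)^\kappa)$ of them. Since $\kappa<\delta$, the sum over $\rho'$ is $O(R^s\rho^{-\delta})$.

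If $\rho'>R$, the horoball contains $\xi(R)$. The same count bounds all such points together by $O((R/\rho)^\kappa)$, which is acceptable. ∎

**Lemma 6.2.** *Let $qK\le Y$. The number of $y\in\Gamma w$ with $|y|\asymp Y$, lying in a given class modulo $q$, and with $\hat y$ in a given ball of radius $1/K$, is $O(Y^\delta(qK)^{-s})$.*

*Proof.* Split the class into classes modulo $q_0q$, where $q_0$ is a large constant. Let $y\ne y'$ lie in one of them. They are nonproportional future vectors with the same value $Q(w)\le0$, so $Q(y-y')>0$. Hence $Q(y-y')\ge(q_0q)^2$.

With $\lambda=|y'|/|y|$, we also have
$$\lambda Q(y-y')=Q(y'-\lambda y)-(1-\lambda)^2Q(w)\ll1+Y^2|\hat y-\hat y'|^2.$$
Thus $|\hat y-\hat y'|\gg q_0q/Y$. By (2.2), we may move these directions into $\Lambda$ and keep them separated at this scale. Lemma 6.1 bounds their number by $O((Y/q)^\delta K^{-s})$. ∎

### 6.2. Completion of the proof

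Let $\nu_T=T^{-\delta}\sum_{x\in\Gamma w}W(x/T)\delta_x$. By linearity we may assume $\mathfrak n(W)>0$. We verify the two hypotheses of Proposition 3.1.

**Equidistribution.** By [OS13, Theorem 1.2 and §7], in polar coordinates $x=\rho\xi$ the measure $\mathfrak n$ is a positive multiple of $\rho^{\delta-1}d\rho\,d\mu(\xi)$. It is $\Gamma$-invariant.

The same theorem applies to $\Gamma(M)$, which has the same Patterson–Sullivan measure up to scale. So all the orbits $\Gamma(M)\gamma w=\gamma\Gamma(M)w$ have the same limit measure. Each class of $\Gamma w$ modulo $M$ contains equally many of these orbits. This proves hypothesis (1), with $\nu=W\mathfrak n$.

**Decomposition into blocks.** Fix $\theta$, and let $P$ and $Z$ be as in Theorem 3.3. We may assume that $Z$ is large.

Choose a smooth compactly supported function $0\le\varphi\le1$ on $\mathbb R^d$, equal to $1$ on a large ball about $0$. Order the elements $g\in\Gamma$ with $Z^{1/2}\le\|g\|\le Z$ by increasing norm, and set
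$$\varphi_g(x)=\varphi\bigl(\|g\|(\hat x-\xi_g)\bigr),\qquad\psi_g=\varphi_g\prod_{g'<g}(1-\varphi_{g'}).$$
Then $\sum_g\psi_g=1-\prod_g(1-\varphi_g)$. We claim that $\sum_{X\le\|g\|<2X}\psi_g\nu_T$ is a block of scale $X$ and exponent $s$.

Let $x$ be in the support of $\psi_g\nu_T$. Decompose it along $\xi_g$, the antipode of $\xi_g$, and their orthogonal complement, with components $x_+,x_-,x_\perp$. Then $x_+\asymp T$ and $|x_\perp|\ll T/X$. The relation $|x_\perp|^2-2x_+x_-=Q(w)$ gives $|x_-|\ll T/X^2$. Hence $y=g^{-1}x$ has size $|y|\asymp Y$.

Take $\alpha$ to be $X^{-\delta}$ times counting measure on these $g$. Take $\beta$ to be $Y^{-\delta}$ times counting measure on $\{y\in\Gamma w:|y|\asymp Y\}$. The orbit counting theorem gives (B1), and Lemma 6.2 gives (B2).

The weight is $W_g(z)=W(gz/X)\psi_g(gz)$, multiplied by a fixed cutoff in $z$. On its support, (2.1) shows that all derivatives of positive order of $z\mapsto\widehat{gz}$ are $O(1/X)$. Those of $\varphi_{g'}(gz)$ are therefore $O(\|g'\|/X)$. By (2.3), at any point only $O(1)$ elements $g'$ in each dyadic range contribute. Summing the geometric series proves (B3).

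By Theorem 3.3, these $O(\log P)$ blocks contribute $O(P^{-A})$ for some $A>kr$.

**The remainder.** Suppose that $x$ lies in the support of $\nu_T$ and $\prod_g(1-\varphi_g(x))\ne0$. Choose $\xi\in\Lambda$ within $O(1/T)$ of $\hat x$. For a suitable constant $C$, the points $\xi(\rho)$ with $C/Z\le\rho\le Z^{-1/2}/C$ stay far from $\Gamma o$. So they lie in a single horoball.

There are $O(R^{n-1})$ horoballs at distance $\log R+O(1)$ from $o$, and here $R\ll Z^{1/2}$. For each of them, the directions $\xi$ with $\xi(C/Z)$ in the horoball lie in a ball of radius $O((RZ)^{-1/2})$. Thus all the remaining directions are covered by
$$\ll\sum_{R\ll Z^{1/2}\text{ dyadic}}R^{n-1}(Z/R)^{(n-1)/2}\ll Z^{3(n-1)/4}$$
balls of radius $1/Z$.

By Lemma 6.2, the remainder has mass $O(Z^{3n/4-s})=O(P^{-n/(10kr)})$. This is acceptable under Assumption 1.1(B). Since $kr\ge r+1$, hypothesis (2) follows.

Proposition 3.1 now gives the first formula of Theorem 1.4 and a smoothed count of prime points. Summing the latter dyadically shows that there are $O(\epsilon^\delta T^\delta(\log T)^{-r})$ prime points with $|x|\le\epsilon T$, for fixed $\epsilon$ and large $T$. Spheres of $\|\cdot\|_*$ are $\mathfrak n$-null, so approximation from above and below gives the sharp count. Positivity of $\mathfrak S^*$ follows from Lemma 2.2(1). ∎

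## 7. Proof of Theorems 1.2 and 1.3 via free semigroups

We return to arbitrary $\Gamma$ and $w$. Fix $s<\delta$ sufficiently close to $\delta$. We treat cases (A) and (B) here, and reuse the construction for case (C) in Section 8.

### 7.1. A large free semigroup

**Lemma 7.1.** *There are distinct $\xi^\pm\in\Lambda$, closed circular cones $U^\pm\subset\mathbb R^d$ about $\xi^\pm$, and a finite set $\mathcal A\subset\Gamma$ freely generating a Zariski dense semigroup, such that:*

1. *the cones $aU^+$, $a\in\mathcal A$, lie in $U^+$ and meet pairwise only at $0$, and $|ax|\ge2|x|$ on $U^+$;*
2. *$|g^{\pm1}x|\asymp\|g\||x|$ for every word $g$ and every $x\in U^\pm$;*
3. *the weight $\mathrm p(g)=|\mathcal A|^{-\mathrm{length}(g)}$ satisfies $\mathrm p(g)\le\|g\|^{-s}$.*

*Property (2) persists uniformly if we allow further letters $h$ with $h/\|h\|$ close to $\Pi_{\xi^+,\xi^-}$.*

*Proof.* By compactness, there is a pair $(\xi^+,\xi^-)\in\Lambda^2$ with the following property: the Poincaré series, restricted to the $g$ with $(\xi_g,\xi_{g^{-1}})$ in any neighborhood of the pair, has exponent $\delta$. Moving $\xi^+$ by an element of $\Gamma$ preserves this property. So we may assume $\xi^+\ne\xi^-$.

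Let $U^\pm\subset\widetilde U^\pm$ be the cones of angles $\epsilon$ and $2\epsilon$ about $\xi^\pm$, with $\epsilon$ small. By (2.1), for a small enough neighborhood, each large $g$ as above satisfies $g^{\pm1}\widetilde U^\pm\subset U^\pm$. It also satisfies $|g^{\pm1}x|\gg\|g\||x|$ on $\widetilde U^\pm$.

Take $s<s'<\delta$. For arbitrarily large $R$, at least $R^{s'}$ of these elements have norm in $[R,2R]$. By (2.3), we can select a set $\mathcal A$ of at least $(2R)^s$ of them whose directions $\xi_a$ are $(\log R)/R$-separated. By Lemma 2.1, we may include $d$ elements whose directions approximate $d$ fixed linearly independent points of $\Lambda$ near $\xi^+$.

Now (1) follows from (2.1), and it implies freeness. Property (3) is immediate. The limit set spans $\mathbb R^d$, which gives Zariski density.

For (2), let $x\in U^+$ be a unit vector. For some fixed $c>0$ and all unit vectors $u$, both $g(x+cu)$ and $g(x-cu)$ lie in the narrow cone $\widetilde U^+$. Their sum is $2gx$, so $|gu|\ll|gx|$. The same argument applies to inverses and to the further letters. ∎

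It follows that $\|gg'\|\asymp\|g\|\|g'\|$ for words. Every infinite word has $O(1)$ prefixes of norm $\asymp R$. Hence
$$\sum_{\|g\|\asymp R}\mathrm p(g)\ll1.\tag{7.1}$$

**Lemma 7.2.** *Fix a nonzero vector $x\in U^\pm$ in a $\Gamma$-invariant lattice $L$, and let $qK\le R$. Consider the words $g$ with $\|g\|\asymp R$ for which $g^{\pm1}x$ lies in a given class modulo $qL$ and has direction in a given ball of radius $1/K$. Their total weight is $O((qK)^{-s})$.*

*Proof.* We treat the sign $+$; the other is symmetric. Cut the word as $g=g_0g_1g_2$, with norms comparable to $K$, $R/(qK)$ and $q$.

By (2.1) and (2.3), there are $O(1)$ choices for $g_0$, each of weight $O(K^{-s})$. The middle factors have total weight $O(1)$ by (7.1).

Given $g_0g_1$, the vector $g_2x$ has size $O(q)$ and lies in a known class modulo $qL$. So it has $O(1)$ possible values. By (2.1) and (2.3), each value arises from $O(1)$ words $g_2$, of weight $O(q^{-s})$. ∎

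### 7.2. Normalization

Replacing $(w,F(x))$ by $(-w,F(-x))$ if necessary, we may assume by (2.2) that $\Gamma w$ has a limit direction in $\Lambda$. For Theorem 1.2, we choose the sign so that $F^*$ is positive at such a direction. By minimality of $\Lambda$, every point of $\Lambda$ is then a limit direction. So we may assume $w\in U^+$.

Let $\xi\in\Lambda$ satisfy $F_1^*(\xi)\neq0$. By Lemma 2.1, there is $\gamma_0\in\Gamma$ with $\gamma_0/\|\gamma_0\|$ close to $\Pi_{\xi,\xi^-}$. It maps $U^+$ into an arbitrarily narrow cone about $\xi$. We replace $F$ by $F\circ\gamma_0$, which preserves all our hypotheses. This has three consequences.

- For Theorem 1.2, we may assume $F^*>0$ on $U^+\smallsetminus\{0\}$.
- In case (A), we may assume $F^*=\langle v,\cdot\rangle$ with $v\in\pm U^-$.
- For Theorem 1.3, it suffices to find arbitrarily large prime points in $\Gamma w\cap U^+$.

To justify the last point, suppose that a polynomial vanishes at all prime points but not on the quadric. After reduction modulo $Q-Q(w)$, its leading form is not divisible by $Q$. But this form vanishes at every $\xi$ as above. The lines through these $\xi$ are Zariski dense in the null cone, which is a contradiction.

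### 7.3. The measures

We insert one short random element into each word to force equidistribution. Let $C_0$ be a large constant. As $T\to\infty$, let $M\to\infty$ through factorials, $\epsilon\to0$ and $H\to\infty$. We do this so slowly that $H\le\log T$ and Lemma 2.1 holds for $(\xi^+,\xi^-)$ and all $\lambda\ge H$. Make the following independent random choices.

- Choose $\lambda\in[H,C_0H]$ and a coset of $\Gamma(M)$, both uniformly. Let $h$ be an element of that coset with $\|h/\lambda-\Pi_{\xi^+,\xi^-}\|<\epsilon$.
- Let $b$ be the shortest prefix of norm at least $T^{1/4}$ of a uniformly random infinite word.

Let $0\le W\in C_c^\infty(\mathbb R^d\smallsetminus\{0\})$ equal $1$ on a sufficiently wide annulus. Summing over all words $\gamma$, define
$$\nu_T=\sum_\gamma\mathrm p(\gamma)\,\mathbb E\bigl[W(x/T)\,\delta_x\bigr],\qquad x=\gamma hbw.$$
This is a measure of mass $O(1)$ on $\Gamma w\cap U^+$.

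**Equidistribution.** For the contributing terms,
$$x/T=\lambda\,|\langle bw,\xi^-\rangle|\,\gamma\xi^+/T+O(\epsilon).$$
The main term does not depend on the coset of $h$. On the other hand, for fixed $\gamma,b,\lambda$, the vector $x$ is uniform on $\mathcal O$ modulo $M$. So every sequence of $T$ has a subsequence along which the limit in Proposition 3.1(1) exists and has the form $\nu\otimes\mathfrak m$.

Successive prefixes of a word have comparable norms. So, for $C_0$ large, each $b$ and each infinite word have a prefix $\gamma$ for which the main term crosses the whole annulus as $\lambda$ varies. Hence $\nu\ne0$. In the setting of Theorem 1.2, the same observation gives
$$(F^*)_*\nu\gg\text{Lebesgue measure on }[\tfrac12,2].\tag{7.2}$$

**Lemma 7.3.** *After an arbitrarily small decrease of $s$, the measure $\nu_T$ is a block of exponent $s$ at every scale $X\le T^{1/2}$.*

*Proof.* Factor $\gamma=g\gamma'$, where $g$ is the shortest prefix of norm at least $X$. Let $\alpha$ be $\mathrm p$ restricted to these prefixes. Let $\beta$ be the restriction of $\sum_{\gamma'}\mathrm p(\gamma')\,\mathbb E\,\delta_{\gamma'hbw}$ to $|y|\asymp Y$. Let $W_g(z)$ be $W(gz/X)$ times a fixed cutoff. Only (B2) needs proof.

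Suppose $qK\le T^{1/5}$. Then $\|\gamma'\|\gg K$, so the direction of $y$ determines that of $\gamma'w$ up to $O(1/K)$. By Lemma 7.2, the possible $\gamma'$ have total weight $O(K^{-s})$. For fixed $\gamma'$ and $h$, the class of $y$ determines that of $bw$. This class has probability $O(q^{-s})$, again by Lemma 7.2.

Suppose $qK>T^{1/5}$. Fix $h$ and repeat the proof of Lemma 7.2 for $\gamma'hb$, treating $h$ as a letter of weight $1$. The cuts can now be placed up to factors $O(H)$, so each count $O(1)$ becomes $H^{O(1)}$.

By Lemma 7.1(1), a word containing $h$ is determined by its value in $\Gamma$ and the position of $h$. There are $O(\log T)$ possible positions and lengths. We obtain the bound $(\log T)^{O(1)}(qK)^{-s}$, and a small decrease of $s$ absorbs the logarithms. ∎

### 7.4. Completion of the proof in cases (A) and (B)

In case (B), we have $s_*<\delta$. So hypothesis (2) of Proposition 3.1 follows from Lemma 7.3 and Theorem 3.3.

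In case (A), Dirichlet's theorem gives $P=\operatorname{ht}(\theta)\le T^{1/2}$. Write $\theta=a/q+t/T$, with $a/q$ reduced, $K=\max(1,|t|)$ and $P=qK$. We use the block of scale $X=P$, so that $Y\ge P$.

Let $x_g=Jg^{-1}v\in\mathbb Z^d$ be the coefficient vector of $F^*\circ g$. Poisson summation gives
$$\mathcal E(g,g')\ll\bigl(1+Y\|\theta(x_g-x_{g'})\|_{\mathbb Z}\bigr)^{-d-1}.$$

Suppose that $\theta x_g$ lies in a given cube of side $1/Y$ modulo $\mathbb Z^d$. Since $|tx_g/T|\ll K/Y\le1/q$, there are $O(1)$ possibilities for $x_g$ modulo $q$. For each of them, $x_g$ lies in $O(1)$ balls of radius $X/K$. By Lemma 7.2, these $g$ have total weight $O(P^{-s})$.

Summing over the cubes in Lemma 5.1 gives
$$|S(\theta)|^2\ll P^{d-2s}.$$
This is hypothesis (2), because $s-d/2>2$.

In both cases, (3.3) and Lemma 2.2(1) produce arbitrarily large prime points in $U^+$. This proves Theorem 1.3 in cases (A) and (B).

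Finally, suppose that infinitely many positive admissible integers $m$ are not represented. Take $T=m^{1/k}$ and pass to a subsequence. We have $\mathfrak J(1)>0$ by (7.2), and $\mathfrak S(m)\gg1$ by Lemma 2.2(2). This contradicts (3.2) and proves Theorem 1.2. ∎

## 8. Proof of Theorem 1.3 for several linear forms

We now assume (C), and write $F_j^*=\langle v_j,\cdot\rangle$. The new difficulty is that a rational combination of the $v_j$ may have a large stabilizer in $\Gamma$. We avoid this by localizing at a point far from all rational hyperplanes.

We keep the measures $\nu_T$ of Section 7. Let $T\to\infty$ along a sequence with limit $\nu\otimes\mathfrak m$, and put $\nu_F=(F^*)_*\nu$.

### 8.1. Choice of a Diophantine point

**Lemma 8.1.** *There is $\tau\in\mathbb R^r$ such that*
$$|u\cdot\tau|\gg|u|^{-r}\quad(0\ne u\in\mathbb Z^r),\qquad\nu_F(B(\tau,\rho))\gg\rho^r\quad(0<\rho\le1).$$

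*Proof.* The second property holds $\nu_F$-almost everywhere, by differentiation of measures. We show the same for the first.

Let $\mu_0$ be the law of the limit direction of a uniformly random infinite word. By (7.1), $\nu(gU^+)\ll\mathrm p(g)$. So the law of the direction under $\nu$ is absolutely continuous with respect to $\mu_0$.

On the boundary, $|\widehat{g\xi}-\widehat{g\xi'}|^2=|\xi-\xi'|^2/(|g\xi||g\xi'|)$. By Lemma 7.1, every ball in $\operatorname{supp}\mu_0$ therefore lies between two cylinders whose lengths differ by $O(1)$. In particular, $\mu_0$ is doubling.

Guivarc'h's regularity theorem [BQ16, Theorem 14.1] gives $c>0$ such that $\mu_0\{|\ell|<\epsilon\|\ell\|\}\ll\epsilon^c$ for all nonzero linear forms $\ell$. Apply it to the forms $\ell\circ g$. On every ball $B$ in the support, $\ell$ does not vanish identically, and
$$\mu_0\{\xi\in B:|\ell(\xi)|<\epsilon\sup\nolimits_B|\ell|\}\ll\epsilon^c\mu_0(B).$$

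Thus the map $(F_j^*/F_1^*)_{j\ge2}$ is good and nonplanar for $\mu_0$ near almost every point. Kleinbock–Lindenstrauss–Weiss [KLW04] (see also [Kle08]) proved that such a map sends almost every point, for a doubling measure, to a vector that is not very well approximable. This gives the first property. ∎

### 8.2. A localized exponential sum

Fix $0\le\chi\in C_c^\infty(\mathbb R^r)$ equal to $1$ on the unit ball. Put $\eta=1/(2r+4)$.

**Lemma 8.2.** *Let $1\le N\le T^{1/4}$ and $R=N^{\eta/(4r)}$. Suppose that $|m/T-\tau|\le1/R$, $\operatorname{ht}(\theta)\ge N^\eta$ and $P(\theta)\ll N^4$. Then*
$$\int\chi\bigl(R(F(x)-m)/T\bigr)\,e(\theta\cdot F(x))\,d\nu_T(x)\ll N^{-4r-4}.$$

*Proof.* We may assume that $N$ is large. For $0\le i\le r$, put $X_i=R^{(10r^2)^{i-r}}$. For a large constant $C$, let
$$L_i=\operatorname{span}\{z\in\mathbb Z^r:|z|\le CX_i,\ \|z\cdot\theta\|_{\mathbb Z}\le R^3/T\}.$$
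The space $L_r$ is proper, since otherwise Cramer's rule would give $\operatorname{ht}(\theta)\ll R^{r+2}$. So $L_i=L_{i-1}$ for some $i\geq1$.

Put $X=X_i$. There is a nonzero integer vector $u$ orthogonal to $L_i$ with $|u|\ll X_{i-1}^r=X^{1/(10r)}$. Put $v=\sum_ju_jv_j$.

View $\nu_T$ as a block of scale $X$, and discard the prefixes $g$ that do not contribute to the integral. By (2.1), the remaining prefixes satisfy $F^*(\xi_g)=c_g\tau+O(1/X)$ with $c_g\asymp1$. Lemma 8.1 then gives $|\langle v,\xi_g\rangle|\gg|u|^{-r}$.

By (2.1) again, the vector $g^{-1}v$ determines $\xi_{g^{-1}}$ up to $O(|u|^{r+1}/X)=O(X^{-1/2})$. So, by Lemma 7.2, the pairs with $g^{-1}v=g'^{-1}v$ have total weight $O(X^{-s/2})$.

Now expand $\chi$ by Fourier inversion. Up to an error smaller than any power of $1/N$, it suffices to bound the exponential sum of the restricted block at frequencies $\theta'=\theta+O(R^{3/2}/T)$. These satisfy $P(\theta')\ll N^5$.

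Let $\mathsf D$ be the integer matrix with columns $J(g^{-1}-g'^{-1})v_j$. By Poisson summation, $\mathcal E(g,g')$ is negligible unless $\|\mathsf D\theta'\|_{\mathbb Z}\le R/Y$. In that case every row of $\mathsf D$ lies in $L_i$. Hence $\mathsf Du=0$, that is, $g^{-1}v=g'^{-1}v$.

Lemma 5.1 now bounds the square of the sum by $O(N^{5(d-s)}X^{-s/2})$. We have $X\ge N^{c_r}$ for some $c_r>0$ depending only on $r$. So the lemma follows when $C_r$ is large enough. ∎

Apply Lemma 8.2 with $\theta=a/q$ and $N=q$, and let $T\to\infty$. Together with Lemma 8.1, this gives $\mathcal G(a/q)\ll q^{-4r-3}$. So Lemma 2.2 applies.

### 8.3. Completion of the proof

Choose a smooth $\varphi\ge0$ supported in the unit ball of $\mathbb R^r$, with integral $1$ and $\varphi(0)>0$. Summing over reduced fractions in $\mathbb Q^r$, put
$$\Phi_N(\theta)=\sum_{a/q,\ q\le N}\widehat\varphi\bigl(T(\theta-a/q)/N\bigr).$$
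Its Fourier coefficients are
$$K_N(z)=\int\Phi_N(\theta)e(\theta\cdot z)\,d\theta=(N/T)^r\varphi(Nz/T)\sum_{a/q\bmod1,\ q\le N}e(a\cdot z/q).$$

Let $N_1$ be the largest power of two not exceeding $T^{1/4}$, and fix a large power of two $N_0$. Then
$$\mathbf 1_{\{0\}}=K_{N_0}+\sum_{N_0\le N<N_1\text{ dyadic}}(K_{2N}-K_N)+(\mathbf 1_{\{0\}}-K_{N_1}).$$
Evaluate this at $F(x)-m$, where $|m-T\tau|\ll T^{9/10}$, and integrate against $\nu_T$.

The difference indexed by $N$ is supported on $|z|\le T/N$. So we may insert the cutoff of Lemma 8.2 without changing it. Its Fourier multiplier, $\Phi_{2N}-\Phi_N$ or $1-\Phi_{N_1}$, is bounded. We split the frequencies as follows.

- Where $\operatorname{ht}(\theta)<N^\eta$, the multiplier is $O(N^{\eta-1})$. By (3.1), this part contributes $O(T^{-r}N^{-1/2})$.
- For $N<N_1$, the region $\operatorname{ht}(\theta)>N^3$ contributes $O(T^{-r}N^{-1})$, by the rapid decay of $\widehat\varphi$.
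- The remaining frequencies have measure $O(N^{4r+3}T^{-r})$, also when $N=N_1$. By Lemma 8.2, they contribute $O(T^{-r}N^{-1})$.

Let $\mathfrak S_{N_0}$ be the singular series truncated to $q\le N_0$. Passing to the limit in the term $K_{N_0}$, we obtain
$$T^r\nu_T\{F=m\}=\mathfrak S_{N_0}(m)\int N_0^r\varphi\bigl(N_0(z-\tau)\bigr)\,d\nu_F(z)+O(N_0^{-1/2})+o(1).$$
The integral is $\gg1$ uniformly in $N_0$, by Lemma 8.1. So for large $N_0$ and $T$, every such $m$ in the residue class of Lemma 2.2(1) is represented.

The coordinates of $\tau$ are nonzero. For large $x$, the interval $[x,x+x^{9/10}]$ contains a prime in any fixed invertible residue class [Hux75]. We may therefore choose $m$ with every $|m_j|$ prime. This gives arbitrarily large prime points in $\Gamma w\cap U^+$, and completes the proof of Theorem 1.3. ∎
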